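\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator*{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Limits on derandomizing agreement tests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

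\begin{abstract}
We prove that agreement tests (direct product tests) with small error cannot be fully derandomized. Let $S$ be a family of $k$-element subsets of an $n$-element set. Suppose that $S$ amplifies distance with error $2^{-K}$ and supports a constant-query test with soundness error $2^{-K}$. We give lower bounds on $|S|$ that hold for every such family and every such test. Their consequences include the following.
\begin{itemize}
\item If $|S|=\poly(n)$ and $k=n^{o(1)}$, then the error is at least $n^{-o(1)}$. So no direct product test has the parameters of the sliding scale conjecture, for any constant number of queries. Such an obstruction was known only for two queries.
\item For three queries and $k^{\Omega(1)}\le n\le 2^K$, the smallest possible size is $n^{\Theta(K/\log(2k/K))}$. We construct a test that attains it. When $K=\Theta(k)$, no family improves on the family of all $k$-sets by more than a constant in the exponent.
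\item For all larger $n$, a three-query test with error $2^{-\Omega(k)}$ needs $2^{\Omega(k^2)}\cdot n$ sets. This applies in particular to every high dimensional expander that supports such a test.
\end{itemize}
The lower bounds come from a cheating strategy that passes small ``containers'' from one queried set to the next. It does not depend on the test, which may be adaptive and have two-sided error.
\end{abstract}

\tableofcontents

\section{Introduction}

An agreement test checks whether many local functions are pieces of one global function. Fix a ground set $V$ of size $n$ and a family $S$ of $k$-element subsets of $V$. The input is an \emph{ensemble} $f=\{f_s:s\to\{0,1\}\}_{s\in S}$. It is \emph{perfect} if there is a function $g:V\to\{0,1\}$ with $f_s=g|_s$ for all $s$. The test reads a constant number of the $f_s$ and tries to decide whether this is the case.

We study the low acceptance regime. Informally, we say that $S$ supports a test \emph{with error $2^{-K}$} if two conditions hold.
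\begin{itemize}
\item \emph{Amplification.} For every $U\subseteq V$, all but a $2^{-K}$ fraction of the sets in $S$ meet $U$ in roughly the right proportion.
\item \emph{Soundness.} If the test accepts with probability $\eps\ge 2^{-K}$, then one global function is close to $f_s$ for a $\poly(\eps)$ fraction of the sets $s$.
\end{itemize}
The first condition is the reason to encode $g$ by its restrictions. The second lets a verifier trust the encoding. Formal definitions are in Section~\ref{sec:defs}.

\paragraph{Why ask for a sparse family.}
When an agreement test is used in a PCP, $|S|$ governs the proof length, $2^k$ governs the alphabet size, and $2^{-K}$ governs the soundness error. One wants all three to be small. The family of all $k$-sets has a three-query test with the optimal error $2^{-\Omega(k)}$ \cite{IKW12,DL23}, but it has about $n^k$ members. Subspaces of constant dimension form a family of polynomial size, but give error only $k^{-\Omega(1)}$ \cite{IKW12}.

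The ideal test would have $k=O(\log n)$, $|S|=\poly(n)$ and error $n^{-\Omega(1)}$. These are the parameters of the sliding scale conjecture \cite{BGLR93}. With two queries the error cannot go below $1/\poly(k)$, even on the family of all $k$-sets \cite{DG08}. Dinur and Meir \cite{DM11} pointed out that no lower bound was known for three queries, and asked for a derandomized three-query test with smaller error. Later, Dinur and Kaufman \cite{DK17} and Dikstein and Dinur \cite{DD19} found many families of linear size with tests in the high acceptance regime. They raised the general question of which set systems support agreement tests, in the hope of reaching more efficient PCPs. That work gives sufficient conditions. Here we give a necessary one, and it rules out the ideal test.

\subsection*{Main Results}

Logarithms are in base $2$. Our main theorem is a tradeoff between size, error and number of queries.

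\begin{theorem}[Size lower bound, short version of Theorem~\ref{thm:main}]\label{thm:intro}
Fix $q\ge3$. Suppose that $S$ supports a $q$-query test with error $2^{-K}$, and that $m=\min(K,\log n)$ is at least a large constant times $\log k$. Then
\[
\log\frac{|S|}{n}=\Omega\Big(K\cdot\Big(\frac{m}{\log k}\Big)^{1/(q-2)}\Big).
\]
For $q=3$, moreover, $\log(|S|/n)=\Omega\big(Km/\log(2k/K)\big)$.
\end{theorem}

The amplification condition alone can be met with $\log(|S|/n)=O(K)$, by walks on an expander. The additional factor is the price of testability. For families of polynomial size it has the following consequence.

\begin{corollary}[Polynomial size, short version of Corollary~\ref{cor:poly}]
If $|S|=\poly(n)$ and $k=n^{o(1)}$, then every constant-query test has error at least $n^{-o(1)}$. If $k=\poly\log n$, then every three-query test has error at least $2^{-O(\sqrt{\log n\log\log n})}$.
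\end{corollary}

The condition $k=n^{o(1)}$ cannot be dropped, because subspaces give polynomial size and polynomially small error when $k=n^{\Omega(1)}$.

Our second theorem shows that the three-query bound is tight whenever the error is at most $1/\poly(n)$.

\begin{theorem}[A matching test, short version of Theorem~\ref{thm:upper}]
There are explicit families with $|S|\le n^{O(K/\log(2k/K))}$ that support a three-query test with error $2^{-K}$. They exist throughout the range from $K=\Theta(\log k)$ to $K=\Theta(k)$.
\end{theorem}

At the two ends of this range we recover the parameters of \cite{IKW12} and of \cite{DL23}. Together, the theorems show that for $n\le 2^{O(K)}$ the optimal size of a three-query test is $n^{\Theta(K/\log(2k/K))}$. For example, with $k=\Theta(\log n)$ and error $n^{-\Theta(1)}$ it is $n^{\Theta(\log n)}$, so no derandomization is possible at all.

We do not have matching constructions for $q\ge4$, or for $\log n\gg K$. Our results concern direct product encodings, and they do not disprove the sliding scale conjecture.

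\subsection*{Overview of the proof of the main theorem (Theorem~\ref{thm:main})}

Think of the queried sets $s_1,\dots,s_q$ as players who must answer consistently without following a single global function. A message of $\gamma K$ bits can be guessed with probability $2^{-\gamma K}$. So we may give the players a referee who sees all $q$ sets and broadcasts such a message.

The players use the message to give each of their vertices a \emph{label}, and each label comes with its own random global function. They succeed if common vertices receive the same label. We need each player to use few labels, and each label to be either confined to a small part of $V$ or used by few sets. In that case a global function explaining many answers would violate amplification (Lemma~\ref{lem:far}).

Sparsity enters through containers. Suppose that each vertex lies in at most $2^R$ sets. Then every subset $t$ of a set in $S$ has a \emph{fingerprint} of about $j$ vertices, which determines a \emph{container} $L\supseteq t$ of size at most $k2^{R/j}$. Two players can learn a container for their intersection from about $j\log k$ bits. They would like to use $L$ as the label of all the vertices in $L$.

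The difficulty is that $L$ may meet the set of a third player, who does not know $L$. We then take a fingerprint of that intersection. The first two players can locate it inside $L$, and the third inside its own set, so all three learn a new container $L'$. The vertices of $L\setminus L'$ keep the label $L$, and the vertices of $L'$ are passed on to the larger group. Locating a vertex in $L$ costs $\log|L|$ bits, so each such step multiplies the logarithm of the container size by about $R/K$. After $q-2$ steps all players but one know the container. A few of its vertices then serve as a label known to everyone. This last step is affordable when $(R/K)^{q-2}\log k\ll m$, which is the tradeoff in Theorem~\ref{thm:intro}.

\subsection*{More background and context}

Direct product testing was introduced by Goldreich and Safra \cite{GS00}. In the high acceptance regime, the results of \cite{DK17,DD19} were recently extended by Kaufman and Pham \cite{KP26}. In the low acceptance regime, families of linear size with arbitrarily small constant error were constructed in \cite{BLM24,DDL24}; see also \cite{OS25,DOV26}. They led to PCPs of quasi-linear length \cite{BMVY25}. The algebraic PCPs of \cite{DFKRS11,DHK15} reach much smaller error, but they are not based on direct product encodings and our bounds do not apply to them.

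The closest earlier negative results are the two-query example of Dinur and Goldenberg \cite{DG08} and the limits on derandomized parallel repetition of two-prover games in \cite{FK95,MRY16}. The idea that two players can guess a shared vertex and use it to select a global function comes from \cite{FK95,DG08}. Dikstein and Hopkins \cite{DH24} proved super-exponential degree lower bounds for certain high dimensional expanders. Their hypothesis is spectral expansion together with regularity, while ours is the existence of a test.

Fingerprints and containers go back to Kleitman and Winston \cite{KW82}, and were developed in \cite{BMS15,ST15}. We need only a simple greedy version. Our test in Section~\ref{sec:upper} is a Z-test in the sense of \cite{IKW12}, and the first step of its analysis follows their argument. Moshkovitz \cite{Mos17} obtained a similar dependence of the error on the field size for low degree tests.

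\section{Agreement Tests with Small Error}\label{sec:defs}

\subsection{Set systems and tests}

\begin{definition}[Set system]
Let $k\ge2$. A \emph{$k$-set system} $X=(V,S,\mu)$ consists of a set $V$ of size $n$, a family $S$ of subsets of $V$ of size at most $k$, and a distribution $\mu$ on the members of $S$ of size exactly $k$.
\end{definition}

We allow smaller sets in $S$ so as to include tests that also query intersections.

\begin{definition}[Amplification]
$X$ is \emph{$K$-amplifying} if for every $U\subseteq V$,
\[
\Prob_{s\sim\mu}\Big[\frac{|s\cap U|}{k}>\frac{|U|}{n}+\frac1{10}\Big]\le 2^{-K}.
\]
\end{definition}

\begin{example}
Some condition of this kind is needed for a lower bound. If $S$ is a partition of $V$ into sets of size $k$, then every ensemble is perfect and there is nothing to test. See \cite{GK19} for further small families that are testable but do not amplify.
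\end{example}

Write $\dist$ for relative Hamming distance. The \emph{global agreement} of an ensemble is
\[
\agr(f)=\max_{g:V\to\{0,1\}}\ \Prob_{s\sim\mu}\big[\dist(f_s,g|_s)\le 1/10\big].
\]

\begin{definition}[Sound test]
A \emph{$q$-query test} is a randomized, possibly adaptive algorithm that reads at most $q$ of the functions $f_s$, and accepts every perfect ensemble with probability at least $1/2$. Let $\acc(f)$ be the probability that it accepts $f$. The test is \emph{$(K,C)$-sound} if for every ensemble $f$ and every $\eps\ge2^{-K}$,
\[
\acc(f)\ge\eps\quad\Longrightarrow\quad\agr(f)\ge(\eps/2)^C .
\]
\end{definition}

These requirements are deliberately weak. The alphabet is binary, closeness is only up to $1/10$, and the queries need not be distributed as $\mu$. We assume $1\le K\le k$ throughout, since $2^{-\Theta(k)}$ is the smallest error that one can hope for.

\subsection{Main theorem: the size of a testable set system}

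\begin{theorem}\label{thm:main}
For every $q\ge2$ and $C\ge1$ there is a constant $A$ for which the following holds. Let $X$ be a $K$-amplifying $k$-set system with a $(K,C)$-sound $q$-query test. Put $m=\min(K,\log n)$ and assume that $m\ge A\log k$. Then $q\ge3$, and
\begin{equation}\label{eq:general}
\log\frac{|S|}{n}\ \ge\ \frac KA\Big(\frac m{\log k}\Big)^{1/(q-2)}.
\end{equation}
If $q=3$, then also
\begin{equation}\label{eq:three}
\log\frac{|S|}{n}\ \ge\ \frac{Km}{A\log(2k/K)}.
\end{equation}
\end{theorem}

In the next two corollaries, $X$ is $K$-amplifying and has a $(K,C)$-sound $q$-query test, with $q\ge 3$ and $C$ fixed.

\begin{corollary}\label{cor:poly}
If $n\ge k^A$ and $|S|\le n^{O(1)}$, then
\[
K=O\big((\log n)^{1-1/(q-1)}(\log k)^{1/(q-1)}\big).
\]
\end{corollary}

\begin{proof}
Put $x=K/\log n$ and $u=\log k/\log n\le1$. We must show that $x=O(u^{1/(q-1)})$. This is clear if $K<A\log k$. Otherwise \eqref{eq:general} gives $x\cdot(\min(x,1)/u)^{1/(q-2)}=O(1)$. For $x\le1$ this says $x^{q-1}=O(u)$. For $x>1$ it says $x=O(u^{1/(q-2)})$, which is stronger than required.
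\end{proof}

\begin{corollary}
Suppose that $K=\Omega(k)$ and that $k$ is large enough. If $n\ge2^k$, then $|S|\ge n\cdot2^{\Omega(k(k/\log k)^{1/(q-2)})}$. For $q=3$ we have $|S|\ge n\cdot 2^{\Omega(k^2)}$ when $n\ge 2^k$, and $|S|\ge n^{\Omega(k)}$ when $k^A\le n\le2^k$.\qed
\end{corollary}

\section{Proof of Main Theorem}

We first state two lemmata and deduce the theorem from them. Throughout this section $T=3\cdot q!$.

\subsection{Labelings}

\begin{definition}[Scattered labeling]
A \emph{labeling} assigns to each $s\in S$ a map $z_s:s\to\cZ$, where $\cZ$ is a finite set of labels. It is \emph{scattered} if every $z_s$ takes at most $T$ values, and every label $z$ has at least one of the following properties.
\begin{itemize}
\item It is \emph{small}: at most $n/(10T)$ vertices $v$ satisfy $z_s(v)=z$ for some $s$.
\item It is \emph{rare}: $\Prob_{s\sim\mu}[z_s\text{ takes the value }z]\le2^{-K}$.
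\end{itemize}
\end{definition}

A labeling and a function $r:\cZ\times V\to\{0,1\}$ define the ensemble
\begin{equation}\label{eq:ensemble}
f_s(v)=r(z_s(v),v).
\end{equation}

The first lemma says that in a sparse system, a short message lets any $q$ sets agree on their labels.

\begin{lemma}[Short messages]\label{lem:messages}
For every $q\ge2$ and $\gamma\in(0,1)$ there is $c>0$ for which the following holds. Let $X$ be a $k$-set system with $\log 2k\le cm$, where $m=\min(K,\log n)$. Let $R\ge1$ satisfy $2^R\ge20Tk|S|/n$. Assume one of the following:
\begin{enumerate}
\item[(a)] $q=2$;
\item[(b)] $q\ge3$ and $R\le cK(m/\log2k)^{1/(q-2)}$;
\item[(c)] $q=3$ and $R\le cKm/\log(2k/K)$.
\end{enumerate}
Then there are a set $\Omega$ of at most $2^{\gamma K}$ messages, and maps $z_{\omega,i,s}:s\to\cZ$ for $\omega\in\Omega$, $i\in[q]$ and $s\in S$, with two properties.
\begin{enumerate}
\item For all $s_1,\dots,s_q\in S$ there is $\omega\in\Omega$ such that the maps $z_{\omega,i,s_i}$, $i\in[q]$, agree on all pairwise intersections.
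\item For every $\omega\in\Omega$ and every $\iota:S\to[q]$, the labeling $s\mapsto z_{\omega,\iota(s),s}$ is scattered.
\end{enumerate}
\end{lemma}

The second lemma is the only place where amplification is used.

\begin{lemma}[Scattered labelings are far from global]\label{lem:far}
Let $X$ be $K$-amplifying, with $20k\le2^{K/(4T)}$. Fix a scattered labeling and choose $r$ uniformly at random. Then the ensemble \eqref{eq:ensemble} satisfies $\E_r[\agr(f)]\le5\cdot2^{-K/(4T)}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\gamma=1/(16T(C+1))$, and let $c$ be given by Lemma~\ref{lem:messages}. Take $A$ large in terms of $q$, $C$ and $c$. Since $K\ge m\ge A\log k$, we may assume that
\begin{equation}\label{eq:large}
\log2k\le cm,\qquad 20k\le2^{K/(4T)},\qquad 2^{\gamma K}\ge4q^q,\qquad 2^{K/(8T)}>5\cdot2^C.
\end{equation}

Suppose that the conclusion fails. If $q=2$, case (a) of Lemma~\ref{lem:messages} applies with any large enough $R$. Otherwise $\log(|S|/n)<Y/A$, where $Y/A$ is the right hand side of \eqref{eq:general} or of \eqref{eq:three}. In both cases $Y\ge K\ge A\log k$. Hence
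\[
R:=Y/A+\log(20Tk)\le(2+\log20T)\,Y/A,
\]
and for large $A$ this $R$ satisfies (b) or (c). So the lemma applies in every case.

Choose a message $\omega\in\Omega$, a map $\iota:S\to[q]$ and a function $r$, uniformly and independently. Let $f$ be the ensemble defined by $r$ and the labeling $s\mapsto z_{\omega,\iota(s),s}$. By Lemma~\ref{lem:far},
\begin{equation}\label{eq:agrsmall}
\E[\agr(f)]\le5\cdot2^{-K/(4T)}.
\end{equation}

Next we bound the acceptance probability. Fix distinct sets $s_1,\dots,s_{q'}$ with $q'\le q$. Apply property 1 of Lemma~\ref{lem:messages}, repeating a set if $q'<q$. With probability at least $p_0=2^{-\gamma K}q^{-q}$, the message is the one it provides and $\iota(s_i)=i$ for all $i\le q'$. In that event each vertex of $\bigcup_i s_i$ has a single label. So the answers $f_{s_1},\dots,f_{s_{q'}}$ are distributed as the restrictions of a uniformly random $g:V\to\{0,1\}$. It follows that every pattern of answers on these sets is at least $p_0$ times as likely for $f$ as for the perfect ensemble of a random $g$.

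Once its coins are fixed, the test is a decision tree of depth at most $q$, and its accepting leaves are disjoint patterns of this kind. Summing over the leaves and averaging over the coins gives $\E[\acc(f)]\ge p_0/2$.

Put $\eps=2^{-2\gamma K}\ge2^{-K}$. By \eqref{eq:large} we have $p_0/2\ge2\eps$, so $\acc(f)\ge\eps$ with probability at least $\eps$. Soundness now gives
\[
\E[\agr(f)]\ge\eps(\eps/2)^C=2^{-C}\,2^{-K/(8T)}.
\]
By the last inequality in \eqref{eq:large}, this contradicts \eqref{eq:agrsmall}.
\end{proof}

\subsection{Proof of the Lemmata}

\subsubsection*{Containers}

Let $(W_s)_{s\in S}$ be subsets of $V$ of size at most $w$, with nonnegative weights. For $a\subseteq V$, let $\nu(a)$ be the total weight of the $s$ with $a\subseteq W_s$. Given $M>1$, the \emph{container} of $a$ is
\[
L(a)=\{v\in V:\ \nu(a\cup\{v\})>\nu(a)/M\}.
\]

\begin{claim}\label{claim:container}
Every container has size at most $wM$. Moreover, for all $a_0\subseteq t\subseteq V$ and every integer $j\ge0$, there is a set $a$ with $a_0\subseteq a\subseteq t$ and $|a|\le|a_0|+j$ such that
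\[
t\subseteq L(a)\qquad\text{or}\qquad\nu(a)\le M^{-j}\nu(a_0).
\]
\end{claim}

\begin{proof}
The size bound follows from $\sum_v\nu(a\cup\{v\})\le w\,\nu(a)$. For the second statement, start from $a=a_0$. As long as some vertex of $t$ lies outside $L(a)$, add it to $a$, stopping after $j$ steps. Each step divides $\nu(a)$ by at least $M$.
\end{proof}

\subsubsection*{Short messages}

\begin{proof}[Proof of Lemma~\ref{lem:messages}]
The constant $c$ is taken small in terms of $q$ and $\gamma$. Note that $n\ge2^{1/c}$.

\medskip\noindent\textbf{Step 1: parameters.}
Put $\beta=\gamma K/(2T)$, $\alpha=\gamma/(8T)$ and $\lambda_1=\log2k$. We choose positive integers $j_1,\dots,j_{q-2}$, and set $\lambda_{h+1}=\lambda_1+R/j_h$, so that the following hold.
\begin{itemize}
\item[(P1)] $\lambda_h\le\alpha m$ for all $h\le q-1$.
\item[(P2)] For $h\le q-2$, a set of size at most $2^{\lambda_h-1}$ has at most $2^\beta$ subsets of size at most $j_h+1$.
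\end{itemize}
We use that a set of size at most $2^{\lambda-1}$, with $\lambda\ge1$, has at most $2^{\lambda j}$ subsets of size at most $j$.

In case (a) we only need $\lambda_1\le\alpha m$, which holds if $c\le\alpha$.

In case (b), let $\Lambda=(m/\lambda_1)^{1/(q-2)}\ge c^{-1/(q-2)}$. For small $c$,
\[
1+4R/\beta\le\big(c^{1/(q-2)}+8Tc/\gamma\big)\Lambda\le\alpha\Lambda .
\]
Take $j_h=\lfloor\beta/(2\lambda_h)\rfloor$. We show by induction that $\lambda_h\le(\alpha\Lambda)^{h-1}\lambda_1$. This bound gives $\lambda_h\le(\alpha\Lambda)^{q-2}\lambda_1\le\alpha m\le\beta/4$, which is (P1). Therefore $j_h\ge\beta/(4\lambda_h)$ and $(j_h+1)\lambda_h\le\beta$. The latter gives (P2). The former gives $\lambda_{h+1}\le(1+4R/\beta)\lambda_h\le\alpha\Lambda\lambda_h$, which completes the induction.

In case (c), let $u=\log(2k/K)$, so that $1\le u\le\lambda_1\le cK$. Fix $\kappa\in(0,1)$ with $\kappa(\log(e/\kappa)+2)\le\gamma/(2T)$. Put $x=\kappa K/u$ and $j_1=\lfloor x\rfloor-1$. For small $c$ we have $x\ge4$, so $j_1\ge x/2$. A set of size at most $k$ has at most $(ek/x)^x$ subsets of size at most $x$, and
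\[
x\log(ek/x)\le x\big(\log(e/\kappa)+u+\log u\big)\le\kappa K\big(\log(e/\kappa)+2\big)\le\beta.
\]
This is (P2). Also $\lambda_2\le\lambda_1+2R/x\le cm+2cm/\kappa\le\alpha m$, which is (P1).

In all cases, put $j_*=\lceil2K/\log n\rceil\le3K/m$. By (P1), a set of size at most $2^{\lambda_{q-1}-1}$ has at most $2^{3\alpha K}\le2^\beta$ subsets of size at most $j_*$.

\medskip\noindent\textbf{Step 2: messages.}
A \emph{node} is a nonempty sequence $\pi$ of distinct elements of $[q]$. There are fewer than $T$ nodes. We write $i\in\pi$ if $i$ occurs in $\pi$, and $\pi i$ for $\pi$ with $i\notin\pi$ appended.

For every node $\pi$ of length $h+1\ge2$, a message specifies two index sets
\[
J_\pi,\ J'_\pi\subseteq\{1,\dots,\lfloor2^{\lambda_h-1}\rfloor\}.
\]
Their size is at most $j_h+1$ if $h\le q-2$, and at most $j_*$ if $h=q-1$. By Step 1 there are at most $2^{2T\beta}=2^{\gamma K}$ messages.

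Fix an order on $V$. For $L\subseteq V$, let $L[J]$ consist of the elements of $L$ whose positions in $L$ belong to $J$. Indices larger than $|L|$ are ignored. Let $E$ be the set of vertices that lie in more than $2^{R-1}$ members of $S$. Then $|E|\le k|S|/2^{R-1}\le n/(10T)$. Write $\bar s=s\setminus E$.

\medskip\noindent\textbf{Step 3: labels.}
Fix a message $\omega$. A set $s$ in role $i$ computes a set $L_\pi$ for every node $\pi\ni i$, by induction on the length of $\pi$. It starts with $L_{(i)}=\bar s$. For a longer node $\pi i'$ containing $i$, it first reads the \emph{fingerprint}
\[
a=\begin{cases}\bar s[J'_{\pi i'}]&\text{if }i'=i,\\ L_\pi[J_{\pi i'}]&\text{if }i\in\pi.\end{cases}
\]
The set $L_{\pi i'}$ is then defined as follows.
\begin{itemize}
\item Suppose that $\pi i'$ has length $h+1\le q-1$. Then $L_{\pi i'}$ is the container of $a$ for the family $S$, with unit weights and $M=2^{R/j_h}$. Its size is at most $k2^{R/j_h}=2^{\lambda_{h+1}-1}$.
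\item Suppose that $\pi i'$ has length $q$. For each $s'\in S$, let $W_{s'}$ be the union of all the sets that $s'$ computes at nodes of length at most $q-1$, over all $q$ roles. These unions depend only on the part of $\omega$ that belongs to those nodes. Use the family $(W_{s'})$ with weights $\mu$ and $M=\sqrt n$. If $\nu(a)\le2^{-K}$, call the node \emph{open} and set $L_{\pi i'}=V$. Otherwise let $L_{\pi i'}$ be the container of $a$.
\end{itemize}
By (P1) we have $|W_{s'}|\le qTn^\alpha$. So at every node that is not open, $|L_\pi|\le qTn^{1/2+\alpha}\le n/(10T)$.

The \emph{name} of an open node is the pair $(\mathsf{open},a)$. The name of any other node is the set $L_\pi$. For each $\pi\ni i$, the set $s$ also computes
\[
D_\pi=L_\pi\setminus\bigcup_{i'\notin\pi}L_{\pi i'} .
\]
Every $v\in\bar s$ lies in some $D_\pi$: take a longest node $\pi\ni i$ with $v\in L_\pi$. Fix an order on the nodes. For $v\in\bar s$, define $z_{\omega,i,s}(v)$ to be the name of the first node $\pi\ni i$ with $v\in D_\pi$. For $v\in s\cap E$, define $z_{\omega,i,s}(v)=E$.

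\medskip\noindent\textbf{Step 4: the labeling is scattered.}
Each set uses at most $T$ labels. A label that is a subset of $V$ has size at most $n/(10T)$ and is given only to its own elements, so it is small. Now consider a label $(\mathsf{open},a)$. A set $s$ that uses it has read $a$ from $\bar s$, or from a set that it computed at a node of length $q-1$. Either way $a\subseteq W_s$. The $\mu$-measure of such sets is at most $\nu(a)\le2^{-K}$, so the label is rare. This proves property 2.

\medskip\noindent\textbf{Step 5: consistency.}
Fix $s_1,\dots,s_q$, with $s_i$ in role $i$. We choose $\omega$ in order of increasing node length. We ensure that all members of a node compute the same set and the same name for it, and that
\begin{equation}\label{eq:cover}
L_\pi\cap\bar s_i\subseteq L_{\pi i}\qquad\text{for all }\pi\text{ and }i\notin\pi .
\end{equation}
Suppose that $L_\pi$ has been determined, where $\pi$ has length $h$. Let $i\notin\pi$ and $t=L_\pi\cap\bar s_i$. We choose a fingerprint $a\subseteq t$.

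Suppose first that $h\le q-2$. If $t$ is empty, take $a=\emptyset$. Otherwise apply Claim~\ref{claim:container} with $j=j_h$ and $a_0=\{v_0\}$ for some $v_0\in t$. Since $v_0\notin E$, we have $\nu(a_0)\le2^{R-1}$. The second alternative of the claim would give $\nu(a)\le1/2$. This is impossible, because $a\subseteq s_i$ implies $\nu(a)\ge1$. Hence $t\subseteq L(a)$ and $|a|\le j_h+1$.

If $h=q-1$, apply the claim with $j=j_*$ and $a_0=\emptyset$. Either $t\subseteq L(a)$, or $\nu(a)\le n^{-j_*/2}\le2^{-K}$ and the node is open. In both cases $t\subseteq L_{\pi i}$.

Let $J_{\pi i}$ and $J'_{\pi i}$ be the positions of $a$ in $L_\pi$ and in $\bar s_i$, respectively. These are legal index sets, since both $L_\pi$ and $\bar s_i$ have size at most $2^{\lambda_h-1}$. Every member of $\pi i$ now reads the same $a$, and \eqref{eq:cover} holds.

By \eqref{eq:cover}, $D_\pi$ is disjoint from $\bar s_i$ whenever $i\notin\pi$. So if $v\in\bar s_i\cap\bar s_{i'}$, then every node $\pi$ with $v\in D_\pi$ contains both $i$ and $i'$. The two sets therefore select the same first node and give $v$ the same label. Vertices of $E$ always receive the label $E$. This proves property 1.
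\end{proof}

\subsubsection*{Scattered labelings}

\begin{proof}[Proof of Lemma~\ref{lem:far}]
Put $\theta=2^{-K/(4T)}$, so that $20k\le1/\theta$. For a label $z$ and a vertex $v$, let
\[
p(z,v)=\Prob_{s\sim\mu}[v\in s\text{ and }z_s(v)=z].
\]
These numbers sum to $k$. Call the pair $(z,v)$ \emph{heavy} if $p(z,v)>\theta/n$, and \emph{light} otherwise. Call a set $s$ heavy if at least $k/2$ of its pairs $(z_s(v),v)$ are heavy, and light otherwise. We show that heavy sets are few, and that a global function can explain only few light sets.

\medskip\noindent\textbf{Heavy sets.}
Let $H_z=\{v:(z,v)\text{ is heavy}\}$. Then $\sum_z|H_z|\le kn/\theta$. Moreover $|H_z|\le n/(10T)$ for every $z$. This is immediate for a small label. For a rare label we have $\sum_vp(z,v)\le k2^{-K}$, so $|H_z|\le nk\theta^{4T-1}\le n/(10T)$.

Select each label independently with probability $\sigma=\theta/(20k)\ge\theta^2$, and let $U$ be the union of the sets $H_z$ over the selected labels. Fix a heavy set $s$. With probability at least $\sigma^T$, all of its labels are selected. These labels contribute at most $n/10$ vertices to $U$. Independently, the other labels contribute at most $\sigma kn/\theta=n/20$ vertices in expectation, and hence at most $n/10$ with probability at least $1/2$.

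So with probability at least $\sigma^T/2$ we have both $|U|\le n/5$ and $|s\cap U|\ge k/2$. For each fixed $U$, amplification bounds the measure of the sets $s$ with this property by $2^{-K}$. Averaging over $U$,
\begin{equation}\label{eq:heavy}
\Prob_{s\sim\mu}[s\text{ is heavy}]\le2\cdot2^{-K}\sigma^{-T}\le2\theta^{2T}\le2\theta .
\end{equation}

\medskip\noindent\textbf{Light sets.}
Let $g$ be a function attaining the maximum in $\agr(f)$, chosen as a deterministic function of $r$. Let $P_s$ be the set of light pairs $(z_s(v),v)$ of $s$, and let $r_s$ be the restriction of $r$ to $P_s$. We measure mutual information in nats.

Order the coordinates $y\in\cZ\times V$ of $r$. Since the bits of $r$ are independent, the chain rule gives
\[
I(g;r_s)\le\sum_{y\in P_s}I(g;r_y\mid r_{<y}).
\]
Each $y$ belongs to $P_s$ with probability at most $\theta/n$ over $s\sim\mu$. Therefore
\begin{equation}\label{eq:info}
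\E_{s\sim\mu}I(g;r_s)\le\frac\theta n\,I(g;r)\le\frac\theta n\,H(g)\le\theta .
\end{equation}

Fix a light set $s$, so that $|P_s|>k/2$. Let $G_s$ be the event that $g(v)\ne r(z,v)$ for at most one fifth of the pairs $(z,v)\in P_s$. This event occurs whenever $\dist(f_s,g|_s)\le1/10$. If $g$ and $r_s$ were independent, Hoeffding's inequality would bound its probability by $e^{-0.09k}\le2^{-K/8}\le\theta$.

Recall the Donsker--Varadhan inequality $\E_P[\phi]\le D(P\|P')+\ln\E_{P'}[e^\phi]$. Apply it to the indicator of $G_s$, with $P$ the joint law of $(g,r_s)$ and $P'$ the product of its marginals. We obtain
\[
\Prob_r[G_s]\le I(g;r_s)+(e-1)\theta .
\]
By \eqref{eq:info}, light sets contribute at most $3\theta$ to $\E_r[\agr(f)]$. By \eqref{eq:heavy}, heavy sets contribute at most $2\theta$.
\end{proof}

\section{An Optimal Three-Query Test}\label{sec:upper}

\subsection{The set system and the test}

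Fix $\eta\in(0,1/10]$ and put $\theta=\eta/16$. Let $Q$ be a prime power, and let $B\ge1$ and $N\ge6$ be integers, such that
\begin{equation}\label{eq:params}
\theta\log Q\ge16\big(2+\log(1/\theta)\big),\qquad Q^{N-4}\ge4B .
\end{equation}
We identify a linear subspace of $\F_Q^N$ with its set of projective points. The ground set $V$ is the disjoint union of $B$ copies of the set of all projective points. We call the copies \emph{blocks}, and write the elements of $V$ as pairs $(j,v)$ with $j\in[B]$.

A \emph{$d$-bundle} is a tuple $x=(x_1,\dots,x_B)$ of $d$-dimensional linear subspaces. We view it as the subset $\{(j,v):v\in x_j\}$ of $V$. Let $S$ be the family of all $5$-bundles, and let $\mu$ be uniform on $S$. Thus
\[
n=B\,\frac{Q^N-1}{Q-1},\qquad k=B\,\frac{Q^5-1}{Q-1},\qquad|S|\le Q^{5NB}\le n^{6B}.
\]

\begin{definition}[The bundle Z-test]\leavevmode
\begin{enumerate}
\item Choose a uniform $5$-bundle $x$.
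\item Choose $2$-bundles $a,b\subseteq x$, uniformly subject to being disjoint.
\item Independently choose uniform $5$-bundles $s\supseteq a$ and $s'\supseteq b$.
\item Accept if $f_s$ and $f_x$ agree on $a$, and $f_x$ and $f_{s'}$ agree on $b$.
\end{enumerate}
\end{definition}

Each of the three queries is distributed as $\mu$, and perfect ensembles are always accepted.

\begin{theorem}\label{thm:upper}
Let $K=\theta B\log Q/16$. The system above is $K$-amplifying. For every finite alphabet $\Sigma$, if an ensemble $\{f_s:s\to\Sigma\}$ passes the bundle Z-test with probability $\eps\ge2^{-K}$, then there is $g:V\to\Sigma$ with
\[
\Prob_{s\sim\mu}\big[\dist(f_s,g|_s)\le\eta\big]\ge\eps/4 .
\]
In particular, the test is $(K,2)$-sound.
\end{theorem}

For fixed $\eta$ we have $\log(2k/K)=\Theta(\log Q)$, so $|S|\le n^{O(K/\log(2k/K))}$. This matches \eqref{eq:three} whenever $m\ge A\log k$ and $\log n=O(K)$. By choosing first $Q$, then $B$ and then $N$, one can approximate any values of $k$, $K$ and $\log n$ in this range up to constant factors.

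\subsection{Proof of Theorem~\ref{thm:upper}}

Put $\zeta=Q^{-\theta B/4}=2^{-4K}$. By \eqref{eq:params}, $2^K\ge2^{B+1}/\theta$. Write $\dist_y$ for relative Hamming distance on a set $y$.

\begin{claim}[Sampling]\label{claim:sample}
Let $u$ be a bundle and $U\subseteq u$. Let $y$ be a uniform $d$-bundle inside $u$, where $d\ge2$. Then
\[
\Prob\Big[\Big|\frac{|U\cap y|}{|y|}-\frac{|U|}{|u|}\Big|>\theta\Big]\le\zeta .
\]
\end{claim}

\begin{proof}
Two random distinct points of $y_j$ form a uniform pair of distinct points of $u_j$. So the density of $U$ in $y_j$ has the correct mean, and its variance is at most $1/(4|y_j|)\le1/(4Q)$. By Chebyshev's inequality, it deviates by more than $\theta/2$ with probability at most $1/(\theta^2Q)$. An overall deviation of more than $\theta$ requires this to happen in at least $\theta B/2$ blocks. The blocks are independent, so the probability is at most $2^B(\theta^2Q)^{-\theta B/2}$. By \eqref{eq:params}, this is at most $\zeta$.
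\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Amplification is Claim~\ref{claim:sample} with $u=V$.

For soundness, we add one more random choice to the test. Independently for each $j$, let $p_j$ be a uniform $3$-dimensional subspace with $a_j\subset p_j\subset x_j$ and $p_j\not\subseteq a_j+b_j$. Put $Z=(s,a,p)$. In each block, $(a_j,p_j,b_j,x_j)$ is uniform over the configurations with $a_j\subset p_j$ and $x_j=p_j\oplus b_j$, because the general linear group acts transitively on them. This has three consequences.
\begin{itemize}
\item[(F1)] Given $p$, the bundle $a$ is uniform in $p$. Given $Z$, the bundle $x$ is uniform among the $5$-bundles containing $p$.
\item[(F2)] Given $(Z,x)$, the bundle $b$ is a uniform $2$-bundle in $x$, conditioned on an event of probability at least $2^{-B}$.
\item[(F3)] Given $Z$, the pair $b\subset s'$ is a uniform nested pair of a $2$-bundle and a $5$-bundle, conditioned on an event of probability at least $1/2$.
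\end{itemize}
The event in (F2) and (F3) is that $b$ is disjoint from $p$. Indeed, a uniform $2$-dimensional subspace of $\F_Q^d$ meets a fixed $3$-dimensional subspace nontrivially with probability at most $2Q^{4-d}$. Take $d=5$ for (F2). For (F3), take $d=N$ and use \eqref{eq:params}.

Let $W$ be the event that the test accepts. Write $\Prob$ for the original distribution and $\nu$ for the distribution conditioned on $W$.

\medskip\noindent\textbf{Step 1: $Z$ predicts the answer on $p$.}
Draw $Z$ from $\nu$, and then draw $x,x'$ independently from $\nu(\cdot\mid Z)$. Both $f_x$ and $f_{x'}$ agree with $f_s$ on $a$, so they agree with each other there.

Compare this with the reference experiment in which $Z$ is drawn from $\Prob$ and $x,x'$ are drawn independently from $\Prob[\,\cdot\mid Z]$. By (F1), in the reference experiment $a$ is uniform in $p$ given $(p,x,x')$. So by Claim~\ref{claim:sample}, the event that $f_x,f_{x'}$ agree on $a$ while $\dist_p(f_x,f_{x'})>\theta$ has reference probability at most $\zeta$.

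The density of our experiment with respect to the reference one is at most $1/(\eps\Prob[W\mid Z])$. Also, $\Prob[W\mid Z]<\theta\eps$ has $\nu$-probability at most $\theta$. Hence
\[
\E[\dist_p(f_x,f_{x'})]\le\theta+\theta+\frac\zeta{\theta\eps^2}\le3\theta .
\]
Fixing the best $x'$ for each $Z$, we obtain functions $h_Z:p\to\Sigma$ with
\begin{equation}\label{eq:predict}
\E_\nu[\dist_p(f_x,h_Z)]\le3\theta .
\end{equation}
When $\nu(Z)=0$, define $h_Z$ arbitrarily.

\medskip\noindent\textbf{Step 2: a global function for each $Z$.}
For $v\notin a_j$, let $Z^{j,v}$ be obtained from $Z$ by replacing $p_j$ with $a_j+v$. Define $g_Z:V\to\Sigma$ by
\[
g_Z(j,v)=h_{Z^{j,v}}(j,v),
\]
with arbitrary values on $a$.

Sample from $\nu$, choose $j$ uniformly, and choose $v$ uniformly in $x_j\setminus(a_j+b_j)$. The event $W$ does not depend on $p$, and $a_j+v$ is a fresh sample of $p_j$. So for each $j$, the pair $(Z^{j,v},x)$ has the same law as $(Z,x)$ under $\nu$. Given this pair and $j$, the point $v$ is uniform among the $Q^2$ points of the new $p_j$ that lie outside $a_j$. By \eqref{eq:predict}, the probability that $g_Z(j,v)\ne f_x(j,v)$ is at most $3\theta(Q^2+Q+1)/Q^2\le4\theta$. The points of $a_j+b_j$ form at most a $1/Q\le\theta$ fraction of $x_j$. Therefore
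\begin{equation}\label{eq:onx}
\E_\nu[\dist_x(f_x,g_Z)]\le5\theta .
\end{equation}

\medskip\noindent\textbf{Step 3: passing from $x$ to $s'$.}
By Claim~\ref{claim:sample} together with (F2) and (F3),
\begin{align*}
\Prob\big[\dist_b(f_x,g_Z)>\dist_x(f_x,g_Z)+\theta\big]&\le2^B\zeta,\\
\Prob\big[\dist_{s'}(f_{s'},g_Z)>\dist_b(f_{s'},g_Z)+\theta\big]&\le2\zeta .
\end{align*}
Under $\nu$, the union of these two events has probability at most $(2^B+2)\zeta/\eps\le\theta$. On $W$ the functions $f_x$ and $f_{s'}$ agree on $b$. Combining this with \eqref{eq:onx} gives
\[
\E_\nu[\dist_{s'}(f_{s'},g_Z)]\le5\theta+2\theta+\theta=\eta/2 .
\]
By Markov's inequality, $\dist_{s'}(f_{s'},g_Z)\le\eta$ has $\nu$-probability at least $1/2$. So it has $\Prob$-probability at least $\eps/2$. Fix a value of $Z$ for which the conditional probability is at least $\eps/2$. By (F3), the law of $s'$ given $Z$ is pointwise at most $2\mu$. Thus $g=g_Z$ is as required.
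\end{proof}

\section{Open Questions}

Our bound weakens as the number of queries grows, but we know of no test that takes advantage of this. Can the exponent $1/(q-2)$ in \eqref{eq:general} be replaced by $1$ for every constant $q$? Also, for three queries, error $2^{-\Omega(k)}$ and $n$ much larger than $2^k$, is the bound $2^{\Omega(k^2)}\cdot n$ attained?

\end{document}
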